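\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dA}{\mathcal{A}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\dE}{\mathcal{E}}
\newcommand{\dF}{\mathcal{F}}
\newcommand{\dG}{\mathcal{G}}
\newcommand{\dH}{\mathcal{H}}
\newcommand{\dM}{\mathcal{M}}
\newcommand{\dN}{\mathcal{N}}
\newcommand{\dP}{\mathcal{P}}
\newcommand{\dS}{\mathcal{S}}
\newcommand{\dU}{\mathcal{U}}
\newcommand{\dV}{\mathcal{V}}
\newcommand{\dW}{\mathcal{W}}
\newcommand{\Nt}{\widetilde{\mathcal{N}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Stop}{\mathsf{Stop}}
\newcommand{\Tree}{\mathsf{Tree}}
\newcommand{\Top}{\mathsf{Top}}
\DeclareMathOperator{\diam}{diam}
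\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\setcounter{tocdepth}{1}

\title[The regularity problem and uniform rectifiability]{The regularity problem characterises uniform rectifiability in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an unbounded Ahlfors $d$-regular set $E\subset\R^n$ with $d<n-1$, we prove that the regularity problem for the David--Feneuil--Mayboroda operator on $\R^n\setminus E$ is solvable in $L^p$ for some $p>1$ if and only if $d$ is an integer and $E$ is uniformly rectifiable. Solvability rests on a variant of the smooth extension of Azzam, Mourgoglou and Villa. The converse holds for all elliptic operators with measurable coefficients and all $p>0$. It also holds in corkscrew domains of codimension one, where it completes the characterisation of uniform rectifiability by the one-sided Rellich inequality and by the weak $L^1$ regularity estimate.
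\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A boundary value problem in an open set $\om\subset\R^n$ raises two questions about the boundary $E=\partial\om$. Does uniform rectifiability of $E$ make the problem solvable? And does solvability force $E$ to be uniformly rectifiable? When $E$ has dimension $d<n-1$, both questions have been studied for the Dirichlet problem, and the second can have a negative answer. Here we consider the regularity problem, that is, the estimate
\[
\|\Nt(\nabla u)\|_{L^p(E)}\lesssim \|u|_E\|_{\dot M^{1,p}(E)}
\]
for solutions $u$, and we show that both answers are positive.

We first describe the setting. Let $0<d\le n-1$ be a real number. A closed set $E$ is \emph{Ahlfors $d$-regular} if it is the support of a measure $\s$ with $\s(B(x,r))\approx r^d$ for $x\in E$ and $0<r<\diam E$. We fix such a measure, for instance $\dH^d|_E$. An open set $\om$ with boundary $E$ is a \emph{corkscrew domain} if each of these balls contains a ball of comparable radius lying in $\om$. No connectedness is required. Throughout, $\om$ is a corkscrew domain, $E=\partial\om$ is Ahlfors $d$-regular, and either $\om$ is bounded or $E$ is unbounded. When $d<n-1$ this just means that $E$ is an unbounded Ahlfors $d$-regular set and $\om=\R^n\setminus E$. Set
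\[
\delta(X)=\dist(X,E),\qquad w=\delta^{d+1-n},\qquad dm=w\,\one_\om\,dX .
\]
We call $L=-\dv\dA\nabla$ an \emph{elliptic operator} if $w^{-1}\dA$ is a real, measurable, bounded and uniformly elliptic matrix on $\om$, and we write $L^*=-\dv\dA^T\nabla$. For $d=n-1$ this is the usual notion. For $d<n-1$ the role of the Laplacian is played by the operators of David, Feneuil and Mayboroda \cite{DFM19},
\[
L_\beta=-\dv\big(D_\beta^{\,d+1-n}\nabla\big),\qquad D_\beta(X)=\Big(\int |X-y|^{-d-\beta}\,d\s(y)\Big)^{-1/\beta}\approx\delta(X),
\]
where $\beta>0$. For $x\in E$ let $\Gamma(x)=\{X\in\om : |X-x|<2\delta(X)\}$, and put
\[
\dN v(x)=\sup_{\Gamma(x)}|v|,\qquad \Nt v(x)=\sup_{X\in\Gamma(x)}\Big(\fint_{B(X,\delta(X)/4)}|v|^2\,dY\Big)^{1/2}.
\]
For $f\in\Lip_c(\R^n)$, let $u_f$ be the finite energy solution of $Lu=0$ with boundary values $f$ (see Section \ref{ss:solutions}). Its conormal derivative is the functional
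\[
\dE(f,\vp)=\int_\om \dA\nabla u_f\cdot\nabla\vp\,dX,\qquad \vp\in\Lip_c(\R^n).
\]
A function $g\ge0$ is a \emph{Haj\l{}asz upper gradient} of $f$ if $|f(x)-f(y)|\le|x-y|(g(x)+g(y))$ for all $x,y\in E$ outside a $\s$-null set.

\begin{definition}
Let $0<p<\infty$. The \emph{regularity problem $(R_p)$} is solvable for $L$ if
\[
\|\Nt(\nabla u_f)\|_{L^p(\s)}\lesssim\|g\|_{L^p(\s)}
\]
for all $f\in\Lip_c(\R^n)$ and all Haj\l{}asz upper gradients $g$ of $f$. For $1<q<\infty$, the \emph{Dirichlet problem $(D_q)$} is solvable if $\|\dN u_f\|_{L^q(\s)}\lesssim\|f\|_{L^q(\s)}$ for all such $f$.
\end{definition}

Our solvability result covers $L_\beta$ and its variable coefficient versions of Dahlberg--Kenig--Pipher type.

\begin{definition}\label{d:dkp}
An elliptic operator $L=-\dv(D_\beta^{\,d+1-n}A\nabla)$ is a \emph{DKP operator} if
\[
\int_{B(x,r)\cap\om}\osc_A(X)^2\,\delta(X)^{d-n}\,dX\lesssim r^d\qquad\text{for } x\in E,\ r>0,
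\]
where $\osc_A(X)$ is the $L^2$ mean oscillation of $A$ on $B(X,\delta(X)/2)$. The constant need not be small.
\end{definition}

We can now state the results.

\begin{maintheorem}\label{t:A}
Let $1\le d\le n-2$ be an integer, let $E\subset\R^n$ be an unbounded uniformly $d$-rectifiable set, and let $\beta>0$.
\begin{enumerate}
\item Let $L$ be a DKP operator on $\R^n\setminus E$ and let $1<p<\infty$. If $(D_{p'})$ is solvable for $L^*$, then $(R_p)$ is solvable for $L$.
\item There is $p_0>1$ such that $(R_p)$ is solvable for $L_\beta$ whenever $1<p<p_0$.
\end{enumerate}
\end{maintheorem}

The converse needs no condition on the coefficients beyond ellipticity, and much less than an $L^p$ bound.

\begin{maintheorem}\label{t:B}
Let $0<d\le n-1$ and let $L$ be any elliptic operator in $\om$. There is $\theta_0>0$, depending only on $n$, $d$ and the Ahlfors regularity, corkscrew and ellipticity constants, with the following property. Suppose that one of the two statements below holds for some $C_0\ge1$, where $B$ ranges over the balls centered on $E$ of radius less than $\diam E$, and $f$ over the $1$-Lipschitz functions supported in $B$.
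\begin{enumerate}
\item For all $B$ and $f$, we have $\s(\{x\in B\cap E:\Nt(\nabla u_f)(x)>C_0\})\le\theta_0\,\s(B)$.
\item For all $B$ and $f$, and all Lipschitz $\vp$ supported in $B$, we have $|\dE(f,\vp)|\le C_0\|\vp\|_\infty\,\s(B)$.
\end{enumerate}
Then $d$ is an integer and $E$ is uniformly $d$-rectifiable.
\end{maintheorem}

\begin{maincorollary}\label{c:C}
If $0<d<n-1$ and $\beta>0$, the following are equivalent.
\begin{enumerate}
\item $d$ is an integer and $E$ is uniformly $d$-rectifiable.
\item $(R_p)$ is solvable for $L_\beta$ for some $p>1$.
\item $(R_p)$ is solvable for some elliptic operator and some $p>0$.
\end{enumerate}
If $d=n-1$ and $\om$ is bounded, then \textup{(1)} is equivalent to \textup{(3)}, and also to each of the following estimates for the Laplacian, required for all Lipschitz $f$ and all Haj\l{}asz upper gradients $g$ of $f$.
\begin{enumerate}
\item[(4)] $\|\Nt(\nabla u_f)\|_{L^{1,\infty}(\s)}\lesssim\|g\|_{L^1(\s)}$.
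\item[(5)] The one-sided Rellich inequality: $\partial_\nu u_f=\dE(f,\cdot)$ is a measure with total variation $\lesssim\|g\|_{L^1(\s)}$.
\end{enumerate}
\end{maincorollary}

Let us place these statements among earlier results, beginning in codimension one. The corkscrew domains in which $(D_q)$ is solvable for the Laplacian for some $q$ were characterised in \cite{AHMMT}. Mourgoglou and Tolsa \cite{MT} proved that $(D_{p'})$ implies $(R_p)$, and with Poggi \cite{MPT} they treated DKP operators when the boundary is uniformly rectifiable. See \cite{DHP,Fen23} for other proofs in Lipschitz domains and in the half-space. Gallegos \cite{Gal} proved the implications from (1) to (3), (4) and (5) in the codimension one part of Corollary \ref{c:C}. He showed that (5) implies the weak-no-boxes condition, which gives (1) in the plane, and that (4) fails for the four-corner Cantor set. He also related the converse to the conjecture of David and Semmes on weak affine approximation of Lipschitz functions (WALA). That conjecture is the subject of a recent paper of Merlo \cite{Mer}, which announces the following result with Mourgoglou: if $d=n-1$, then $(R_1)$ for an operator with bounded measurable coefficients implies uniform rectifiability. For corkscrew domains, Theorem \ref{t:B} contains this statement. It extends it to every $d\le n-1$, to every $p>0$, and to the estimates (4) and (5). Unlike $(R_1)$ for the Laplacian, these two estimates hold without any connectivity, which is why they give characterisations.

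For $d<n-1$, the elliptic theory was built in \cite{DFM21}, with the aim of detecting uniform rectifiability through boundary value problems. David and Mayboroda \cite{DM23}, and Feneuil \cite{Fen22}, proved that the elliptic measure of $L_\beta$ is in $A_\infty(\s)$ when $E$ is uniformly rectifiable. However, David, Engelstein and Mayboroda \cite{DEM} found that for $\beta=n-d-2>0$ the same is true of \emph{every} Ahlfors regular set, even one of fractional dimension. Corollary \ref{c:C} has no exceptional exponent. The regularity problem for $L_\beta$ was solved in $L^2$ by Dai, Feneuil and Mayboroda \cite{DaFMb} when $E$ is a Lipschitz graph with small constant. They also treat a class of small constant operators on $\R^n\setminus\R^d$, which is not contained in ours. To our knowledge, Theorem \ref{t:A}(2) is new already for Lipschitz graphs with large constant.

We end with the ideas behind the proofs and their sources. Azzam, Mourgoglou and Villa \cite{AMV2} extend a Sobolev function from a uniformly rectifiable set by gluing its best affine approximations over Whitney cubes, and they control the result with their Dorronsoro theorem \cite{AMV1}. In \cite{MT,MPT} this extension is then corrected by solving the regularity problem in many Lipschitz subdomains. We do not correct it. Instead, we choose the normal derivatives of the affine maps so that their fluxes are tangential. The flux of the extension is then the divergence of an antisymmetric matrix, up to an error that satisfies a square function estimate (Proposition \ref{p:flux}). The matrix acts like a flux corrector in homogenisation, and it replaces the integration by parts in the vertical variable used in \cite{DHP,Fen23}. Theorem \ref{t:A} follows by the duality method of Kenig and Pipher \cite{KP}.

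For Theorem \ref{t:B} we add, with random signs, many Lipschitz functions whose sum remains Lipschitz. This strategy is taken from \cite{Gal}. To build the functions on a general set we use a quantitative form of the width construction of Alberti, Cs\"ornyei and Preiss \cite{ACP}, in the spirit of Bate \cite{Bat}. The principle that a set must be nearly invariant along the directions of its curves appears qualitatively in \cite{DK}, and a quantitative theory of this kind is developed in \cite{Mer}. We prove what we need in Section \ref{s:windows}, and we use no result from these papers.

\section{Notation and preliminaries}

The notation $a\lesssim b$ stands for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. A ball $B$ has radius $r_B$, and $\lambda B$ is its concentric dilate. We abbreviate $\|\cdot\|_{L^p(\s)}$ to $\|\cdot\|_p$. We write $\dM$ for the uncentered Hardy--Littlewood maximal operator of $\s$, taken over balls centered on $E$. The Grassmannian $\dG(n,k)$ carries the metric $\|\pi_V-\pi_W\|$, where $\pi_V$ is the orthogonal projection onto $V$.

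\subsection{Ahlfors regular sets and solutions}\label{ss:solutions}
Let $B$ be centered on $E$, with radius $r\lesssim\diam E$, let $0<t\le1$, and let $S$ be an affine $k$-plane. Covering by balls of radius $tr$ gives
\begin{gather}
m(\{X\in B:\delta(X)\le tr\})\lesssim t\,r^{d+1},\label{e:layer}\\
\s(\{y\in B:\dist(y,S)\le tr\})\lesssim t^{d-k}r^d.\label{e:tube}
\end{gather}

\begin{lemma}\label{l:poincare}
Let $T\subset B$ be a convex open set which contains a ball of radius $cr$ centered on $E$. If $\phi$ is Lipschitz on $T$ and vanishes on $T\setminus\om$, then
\[
\fint_T|\phi|\,dX\lesssim_c r^{(1-d)/2}\Big(\int_T|\nabla\phi|^2\,dm\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $r=1$. For $y\in E\cap T$, integration along the segments from $y$ gives $\int_T|\phi|\lesssim\int_{T\cap\om}|\nabla\phi(X)|\,|X-y|^{1-n}dX$. Average in $y$, using
\[
\int_{B}|X-y|^{1-n}\,d\s(y)\lesssim\int|X-y|^{1-n-1/4}\,d\s(y)\lesssim w(X)\,\delta(X)^{-1/4}.
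\]
Since $\int_B\delta^{-1/2}dm\lesssim1$ by \eqref{e:layer}, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Let $W_0$ be the completion of $C_c^\infty(\om)$ in the norm $\|\nabla\cdot\|_{L^2(m)}$. It is a space of functions by Lemma \ref{l:poincare}. As usual, it is stable under truncation, and its bounded elements form an algebra. By \eqref{e:layer} and a cut-off near $E$, it contains every function in $\Lip_c(\R^n)$ that vanishes on $E$. For $f\in\Lip_c(\R^n)$, the Lax--Milgram theorem gives a unique $u_f\in f+W_0$ such that $\int_\om\dA\nabla u_f\cdot\nabla v=0$ for all $v\in W_0$. Thus $u_f$ and $\dE(f,\vp)$ depend only on $f|_E$ and $\vp|_E$, and
\begin{equation}\label{e:energy}
\dE(f,f)\approx\int|\nabla u_f|^2\,dm\approx\inf_{v\in C_c^\infty(\om)}\int|\nabla(f+v)|^2\,dm .
\end{equation}

\subsection{Dyadic lattices and Whitney cubes}
Let $\dD$ be a lattice of Christ--David cubes on $E$ (see \cite{Chr} and \cite[Chapter I.3]{DS}). The cubes of side length $\ell(Q)=2^{-j}$ partition $E$, and these partitions are nested. We only use side lengths smaller than $\frac12\diam E$, and $Q\subset R$ is understood to include $\ell(Q)\le\ell(R)$. Each cube has a center $x_Q\in Q$ such that, for a fixed $c_1\in(0,1)$,
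\[
B(Q)\cap E\subset Q\subset B_Q,\qquad B(Q):=B(x_Q,c_1\ell(Q)),\quad B_Q:=B(x_Q,\ell(Q)).
\]
In particular, $\frac12B(Q)$ and $\frac12B(Q')$ are disjoint whenever $Q$ and $Q'$ are.

Let $\dW$ be the family of maximal dyadic cubes $I$ of $\R^n$ with $100\diam I\le\dist(I,\R^n\setminus\om)$. We write $J\sim I$ if $2J\cap2I\ne\varnothing$. In this case $\ell(J)\approx\ell(I)$, and $2J\subset B(X,\delta(X)/4)$ for every $X\in I$. Note that $m(I)\approx\ell(I)^{d+1}$.

Let $X_I$ be the center of $I$. Choose $Q_I\in\dD$ of side length $\ell(I)$ containing a point of $E$ nearest to $X_I$. Each cube of $\dD$ is chosen for boundedly many $I$, and $I\subset\Gamma(x)$ for all $x\in Q_I$. Put $B_I=MB_{Q_I}$, where $M=M(n)$ is so large that $B_I\supset 8J\cup Q_J$ for all $J\sim I$. A sequence $(s_I)_{I\in\dW}$ of nonnegative numbers is \emph{Carleson} if $\sum_{I\subset B}s_I^2\,\ell(I)^d\lesssim r_B^d$ for all balls $B$ centered on $E$.

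\subsection{Uniform rectifiability}
Let $d$ be an integer. The set $E$ is \emph{uniformly $d$-rectifiable} (UR) if, for $x\in E$ and $0<r<\diam E$, a fixed proportion of $E\cap B(x,r)$ lies in the image of a ball of radius $r$ in $\R^d$ under a map with uniformly bounded Lipschitz constant. We use three known facts.

For measures $\mu,\nu$, let $\dist_B(\mu,\nu)$ be the supremum of $r_B^{-d-1}|\int\phi\,d(\mu-\nu)|$ over the $1$-Lipschitz functions $\phi$ supported in $B$. Let $\alpha(B)$ be the infimum of $\dist_B(\s,\nu)$ over the flat measures $\nu=c\,\dH^d|_P$, where $c\ge0$ and $P$ is an affine $d$-plane.

\begin{theorem}[{\cite[Theorem 1.2]{Tol}}]\label{t:tolsa}
If $E$ is UR, then $\alpha(B(x,r))^2\,d\s(x)\frac{dr}r$ is a Carleson measure.
\end{theorem}

\begin{theorem}[{\cite[Proposition III.4.2]{DS}}]\label{t:ds}
If $E$ is UR, there is a constant $C$ with the following property. Given a $\lambda$-Lipschitz function $f$ on $E$, let $\Omega_f(B)$ be the infimum of $r_B^{-1}\fint_B|f-b|\,d\s$ over the affine $b$ with $|\nabla b|\le C\lambda$. Then $\Omega_f(B(x,r))^2\,d\s(x)\frac{dr}r$ is a Carleson measure of norm at most $C\lambda^2$.
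\end{theorem}

\begin{theorem}[{\cite[Theorem II.3.9 and Proposition II.3.18]{DS}}]\label{t:baup}
Call $(x,r)$ $\ve$-good if there is a union $Z$ of affine $d$-planes such that $E\cap B(x,r)$ lies within $\ve r$ of $Z$, and $Z\cap B(x,r)$ lies within $\ve r$ of $E$. Suppose that for each $\ve>0$ the restriction of $d\s(x)\frac{dr}r$ to the pairs which are not $\ve$-good is a Carleson measure. Then $E$ is UR.
\end{theorem}

\subsection{Discrete maximal and square functions}
For a sequence $s=(s_I)_{I\in\dW}$ of nonnegative numbers, set
\[
\dN_Ds(x)=\sup_{I:\,Q_I\ni x}s_I,\qquad \dS_Ds(x)=\Big(\sum_{I:\,Q_I\ni x}s_I^2\Big)^{1/2}.
\]
If $s_I=(\fint_I|v|^2)^{1/2}$, the usual change of aperture argument gives $\|\Nt v\|_p\approx\|\dN_Ds\|_p$. For $v\in W^{1,2}_{\rm loc}(\om)$ we write
\[
s_I(v)=\ell(I)\Big(\fint_I|\nabla v|^2\,dX\Big)^{1/2}\quad\text{and}\quad \dS v=\dS_D\big(s(v)\big).
\]
Both square function estimates in this paper come from the following good-$\lambda$ argument.

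\begin{lemma}\label{l:goodlambda}
Let $h\ge0$ be measurable on $E$. Suppose that for all $\lambda>0$ and $R\in\dD$,
\[
\sum_{I:\,Q_I\subset R,\ Q_I\cap\{h\le\lambda\}\ne\varnothing}s_I^2\,\ell(I)^d\lesssim\lambda^2\s(R).
\]
Then $\|\dS_Ds\|_p\lesssim_p\|h\|_p$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
We may assume that only finitely many $s_I$ are nonzero. The set $\{\dS_Ds>t\}$ is the disjoint union of the maximal cubes $R$ with $\sum_{Q_I\supset R}s_I^2>t^2$. If $x\in R$ and $\dS_Ds(x)>2t$, then $\sum_{x\in Q_I\subset R}s_I^2>3t^2$. By Chebyshev's inequality and the hypothesis with $\lambda=\ve t$,
\[
\s(\{\dS_Ds>2t,\ h\le\ve t\})\lesssim\ve^2\s(\{\dS_Ds>t\}).
\]
Integrate against $t^{p-1}dt$, with $\ve$ small.
\end{proof}

\subsection{Elliptic measure and the Green function}\label{ss:green}
Let $d<n-1$. Denote by $\omega^Y$ the elliptic measure of $L^*$, and by $G(Y,X)\ge0$ its Green function with pole $X$. The following facts are contained in \cite[Chapters 9--11]{DFM21}, up to applications of Harnack's inequality.

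If $h$ is bounded and compactly supported in $\om$, then $\int G(\cdot,X)h(X)\,dX$ is the solution in $W_0$ of $L^*v=h$, and $\int G(Y,\cdot)h(Y)\,dY$ is the solution in $W_0$ of $Lv=h$. Both are bounded and continuous in $\om$. Moreover, for $Q\in\dD$, $I\in\dW$ and a large fixed constant $C_*$,
\begin{align}
\omega^Y(Q)&\gtrsim_K1&&\text{if }\ell(Q)\le\delta(Y)\le\dist(Y,Q)\le K\ell(Q),\label{e:bourgain}\\
\omega^Y(Q_I)&\lesssim\ell(I)^{d-1}G(Y,X)&&\text{if }X\in I,\ \delta(Y)\ge C_*\ell(I).\label{e:cfms1}
\end{align}
For $X\in2I$ one also has $G(Y,X)\lesssim\ell(I)^{1-d}\omega^Y(Q_I)$ if $Y\notin4I$, and $G(Y,X)\lesssim|X-Y|^{2-n}/w(X)$ if $Y\in4I$ and $n\ge3$. Together with \eqref{e:bourgain}, this gives for $n\ge3$
\begin{equation}\label{e:cfms2}
\fint_{2I}G(Y,X)\,dX\lesssim\ell(I)^{1-d}\omega^Y(Q_I)\qquad\text{for all }Y\in\om.
\end{equation}
Finally, if $(D_q)$ is solvable for $L^*$, then each $\omega^Y$ has a density in $L^{q'}(\s)$. By approximation, the function $u(Y)=\int\Psi\,d\omega^Y$ then satisfies
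\begin{equation}\label{e:Dq}
\|\dN u\|_q\lesssim\|\Psi\|_q\qquad\text{for every }\Psi\in L^q(\s).
\end{equation}

\section{Construction of an extension with tangential flux}\label{s:extension}

In this section and the next, $E$ is as in Theorem \ref{t:A}, and $\dA=D_\beta^{\,d+1-n}A$ is the matrix of a DKP operator. We fix $1<p<\infty$, a function $f\in\Lip_c(\R^n)$ and a Haj\l{}asz upper gradient $g$ of $f$, which we set equal to $+\infty$ on the exceptional null set. Implicit constants do not depend on $f$ or $g$. The goal is the following statement.

\begin{proposition}\label{p:flux}
There is a smooth function $F\in f+W_0$ such that
\begin{equation}\label{e:gradF}
\sup_{2I}|\nabla F|\lesssim\dM g(x)\qquad\text{for }I\in\dW,\ x\in Q_I,
\end{equation}
and
\begin{equation}\label{e:flux}
\Big|\int_\om\dA\nabla F\cdot\nabla v\,dX\Big|\lesssim\|g\|_p\,\|\dS v\|_{p'}\qquad\text{for all }v\in W_0.
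\end{equation}
\end{proposition}

\subsection{Approximating planes}
Estimates like the next one are standard in this theory, see \cite{DFM19,DM23,Fen22}. We recall the argument.

\begin{lemma}\label{l:planes}
There are a bounded Carleson sequence $(\alpha_I)$, numbers $c_I\approx1$ and affine $d$-planes $P_I$ such that the maps $\xi_I(X)=X-\pi_{P_I}(X)$ satisfy
\begin{gather}
\fint_{B_I}|\xi_I|\,d\s\lesssim\alpha_I\ell(I),\label{e:beta}\\
|\xi_I|\approx\ell(I)\quad\text{and}\quad\big|D_\beta-c_I|\xi_I|\big|\lesssim\alpha_I\ell(I)\qquad\text{on }2I.\label{e:Dbeta}
\end{gather}
\end{lemma}

\begin{proof}
Set $B^j=2^{j+1}B_I$ and $\alpha_I=\sum_{j\ge0}2^{-j\beta}\alpha(B^j)$. Since $\alpha$ is bounded, Theorem \ref{t:tolsa} gives $\sum_{I\subset B}\alpha(2^{j+1}B_I)^2\ell(I)^d\lesssim(1+j)r_B^d$. Hence $(\alpha_I)$ is Carleson.

Let $\ve_1$ be a small constant. If $\alpha_I>\ve_1$, it suffices to take $c_I=1$ and a plane through $x_{Q_I}$ orthogonal to $X_I-x_{Q_I}$. So assume that $\alpha_I\le\ve_1$, and rescale so that $\ell(I)=1$.

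Choose flat measures $\nu_j$ with density $\approx1$, whose planes meet $\frac14B^j$, and with $\dist_{B^j}(\s,\nu_j)\lesssim\alpha(B^j)$. A minimiser has these properties if $\alpha(B^j)$ is small, and otherwise any plane through the center will do. Let $P_I$ be the plane of $\nu_0$. Testing with a cut-off times $|\xi_I|$ gives \eqref{e:beta}. Testing with a bump function supported in $8I$ shows that $P_I\cap4I=\varnothing$ if $\ve_1$ is small. Thus $|\xi_I|\approx1$ on $2I$.

We have $\dist_{B^j}(\nu_j,\nu_{j+1})\lesssim t_j:=\alpha(B^j)+\alpha(B^{j+1})$. Testing as before, we see that the two planes are $Ct_j2^j$-close in $B^j$, and then that the two densities differ by at most $Ct_j$. Therefore $\dist_{B^i}(\nu_j,\nu_{j+1})\lesssim t_j$ for all $i\ge j$, and so $\dist_{B^i}(\s,\nu_0)\lesssim\sum_{j\le i}\alpha(B^j)$.

For $X\in2I$, the function $\phi(y)=\max(|X-y|,1)^{-d-\beta}$ equals $|X-y|^{-d-\beta}$ on $E\cup P_I$. Write $\phi=\sum_{i\ge0}\phi_i$, with $\phi_i$ supported in $B^i$ and $\Lip(\phi_i)\lesssim2^{-i(d+\beta+1)}$. Then
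\[
\Big|D_\beta(X)^{-\beta}-\int\phi\,d\nu_0\Big|\lesssim\sum_i2^{-i\beta}\sum_{j\le i}\alpha(B^j)\lesssim\alpha_I .
\]
By scaling, $\int\phi\,d\nu_0=(c_I|\xi_I(X)|)^{-\beta}$, with $c_I\approx1$ independent of $X$. This proves \eqref{e:Dbeta}.
\end{proof}

Let $\Pi_I$ be the orthogonal projection onto the linear space parallel to $P_I$, and let $\Pi_I^\perp=\mathrm{Id}-\Pi_I$.

\begin{lemma}\label{l:affine}
Every affine function $b$ satisfies
\begin{equation}\label{e:tangential}
|\Pi_I\nabla b|\lesssim\ell(I)^{-1}\fint_{Q_I}|b|\,d\s+\alpha_I|\nabla b|.
\end{equation}
Moreover, if $J\sim I$, then
\begin{equation}\label{e:planesclose}
\|\Pi_I-\Pi_J\|+\ell(I)^{-1}\sup_{B_I}|\xi_I-\xi_J|\lesssim\alpha_I+\alpha_J .
\end{equation}
\end{lemma}

\begin{proof}
If $\Pi_I\nabla b\ne0$, then $S=P_I\cap\{b=0\}$ is a $(d-1)$-plane, and
\[
|\Pi_I\nabla b|\dist(y,S)\le|b(\pi_{P_I}y)|+|\nabla b|\,|\xi_I(y)|\le|b(y)|+2|\nabla b|\,|\xi_I(y)| .
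\]
Average over $Q_I$ and use \eqref{e:tube} and \eqref{e:beta} to get \eqref{e:tangential}.

Applied to the components of $\xi_J$, this gives $\|\Pi_I\Pi_J^\perp\|\lesssim\alpha_I+\alpha_J$, and the same holds with $I$ and $J$ exchanged. Since $\Pi_I-\Pi_J=\Pi_J^\perp\Pi_I-\Pi_J\Pi_I^\perp$, the first term in \eqref{e:planesclose} is bounded as claimed. So is the second, because we now control both the gradient of the affine map $\xi_I-\xi_J$ and its mean modulus on $Q_I$.
\end{proof}

\subsection{The coefficients $\gamma_I$}
Following \cite{AMV1}, we set
\[
\gamma_I=\gamma_I(f)=\min_{b\text{ affine}}\Big\{\ell(I)^{-1}\fint_{B_I}|f-b|\,d\s+\alpha_I|\nabla b|\Big\},\qquad g_I=\fint_{B_I}g\,d\s.
\]
Taking for $b$ the mean of $f$ on $B_I$, we see that $\gamma_I\lesssim g_I$. Let $A_I=\fint_IA$ and $o_I=\inf_I\osc_A$. The sequence $(o_I)$ is bounded and Carleson, and
\[
\Big(\fint_I|A-A_I|^2\Big)^{1/2}+|A_I-A_J|\lesssim o_I\qquad\text{for }J\sim I.
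\]
All errors below will be bounded by
\begin{equation}\label{e:defe}
e_I:=\sum_{J\sim I}\big(\gamma_J+(\alpha_I+\alpha_J+o_I)(g_I+g_J)\big)\lesssim\sum_{J\sim I}g_J .
\end{equation}
The next lemma is a form of the Dorronsoro estimate \cite[Theorem A]{AMV1}. As in that paper, we reduce it to the Lipschitz case.

\begin{lemma}\label{l:dorronsoro}
We have $\|\dS_De\|_p\lesssim\|g\|_p$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{l:goodlambda} with $h=g+\dM g$. Let $E_\lambda=\{h\le\lambda\}$ and let $R$ be a cube meeting $E_\lambda$. If $Q_I\subset R$ meets $E_\lambda$ and $J\sim I$, then $J$ belongs to the family
\[
\mathcal J=\{J\in\dW: B_J\subset CB_R,\ B_J\cap E_\lambda\ne\varnothing\},
\]
and in particular $g_J\le\lambda$. As $(\alpha_I)$ and $(o_I)$ are Carleson, it is enough to show that $\sum_{J\in\mathcal J}\gamma_J^2\ell(J)^d\lesssim\lambda^2\s(R)$.

Let $f_\lambda$ be a $2\lambda$-Lipschitz extension of $f|_{E_\lambda}$, and let $\rho=\dist(\cdot,E_\lambda)$. Then $|f-f_\lambda|\le(g+3\lambda)\rho$ almost everywhere on $E$, so
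\[
\gamma_J\lesssim\Omega_{f_\lambda}(B_J)+\lambda\alpha_J+t_J,\qquad t_J:=\fint_{B_J}\frac{\rho}{\ell(J)}\,(g+\lambda)\,d\s .
\]
The first two terms are handled by Theorem \ref{t:ds} and Lemma \ref{l:planes}. For $J\in\mathcal J$ we have $\rho\lesssim\ell(J)$ on $B_J$. Hence $t_J\lesssim\lambda$, and summing a geometric series we get
\[
\sum_{J\in\mathcal J}t_J^2\ell(J)^d\lesssim\lambda\int_{CB_R}(g+\lambda)\sum_{J\in\mathcal J}\frac{\rho\,\one_{B_J}}{\ell(J)}\,d\s\lesssim\lambda\int_{CB_R}(g+\lambda)\,d\s\lesssim\lambda^2\s(R).\qedhere
\]
\end{proof}

\subsection{Definition of $F$}
For $v\in\R^n$ we have $A_Iv\cdot v=A_Iv\cdot\Pi_Iv+\Pi_I^\perp A_Iv\cdot v$. By ellipticity,
\begin{equation}\label{e:oblique}
|v|\lesssim|\Pi_Iv|+|\Pi_I^\perp A_Iv| .
\end{equation}
In particular $\Pi_I+\Pi_I^\perp A_I$ is invertible. Let $b_I$ be a minimiser for $\gamma_I$. There is then a unique affine function $a_I$ such that
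\begin{equation}\label{e:defa}
a_I=b_I\ \text{ on }P_I\qquad\text{and}\qquad\Pi_I^\perp A_I\nabla a_I=0 .
\end{equation}
Take a smooth partition of unity $(\theta_I)$ on $\om$, with $\theta_I\ge0$ supported in the interior of $2I$ and $|\nabla\theta_I|\lesssim\ell(I)^{-1}$. We define
\[
F=\sum_{I\in\dW}\theta_I\,a_I .
\]

\begin{remark}
If $A=\mathrm{Id}$, then $a_I=b_I\circ\pi_{P_I}$, and this is the construction of \cite{AMV2}.
\end{remark}

\begin{lemma}\label{l:aI}
For $J\sim I$ we have
\begin{equation}\label{e:aI}
|\nabla a_I|\lesssim g_I,\qquad|\nabla(a_I-a_J)|+\ell(I)^{-1}\sup_{B_I}|a_I-a_J|\lesssim e_I .
\end{equation}
Consequently $|\nabla F-\nabla a_I|\lesssim e_I$ on $I$, and \eqref{e:gradF} holds. Also, $F\in f+W_0$.
\end{lemma}

\begin{proof}
By \eqref{e:oblique}, $|\nabla a_I|\lesssim|\Pi_I\nabla b_I|$. Applying \eqref{e:tangential} to $b_I$ minus the mean of $f$ on $B_I$, we get $|\nabla a_I|\lesssim\gamma_I+g_I\lesssim g_I$. Moreover $|a_I-b_I|\lesssim|\nabla b_I|\,|\xi_I|$, so \eqref{e:beta} yields
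\begin{equation}\label{e:fa}
\fint_{B_I}|f-a_I|\,d\s\lesssim\gamma_I\ell(I).
\end{equation}
Let $b=a_I-a_J$. Then $\fint_{Q_I}|b|\,d\s\lesssim e_I\ell(I)$ by \eqref{e:fa}, and hence $|\Pi_I\nabla b|\lesssim e_I$ by \eqref{e:tangential}. From \eqref{e:defa} and \eqref{e:planesclose},
\[
|\Pi_I^\perp A_I\nabla b|=|(\Pi_J^\perp A_J-\Pi_I^\perp A_I)\nabla a_J|\lesssim(\alpha_I+\alpha_J+o_I)g_J\le e_I .
\]
Now \eqref{e:oblique} gives $|\nabla b|\lesssim e_I$, and \eqref{e:aI} follows. On $I$ we have $F-a_I=\sum_{J\sim I}\theta_J(a_J-a_I)$. This gives the bound for $\nabla F-\nabla a_I$, and then \eqref{e:gradF} follows from \eqref{e:defe}.

For the last assertion we allow constants $C_f$ depending on $f$. The maps $a_I$ do not depend on $g$, so we may use the pointwise bounds above with $g\equiv\Lip(f)$. They give $|\nabla a_I|+|\nabla F|\le C_f$ and $|F-f|\le C_f\delta$. Next, the competitor $b=0$ shows that $\gamma_I\ell(I)\le\fint_{B_I}|f|\,d\s$. By \eqref{e:tangential} for $b_I$, and \eqref{e:fa},
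\begin{equation}\label{e:decay}
\sup_{B_I}|a_I|+\ell(I)|\nabla a_I|\lesssim\fint_{B_I}|f|\,d\s\le C_f\,\ell(I)^{-d}.
\end{equation}
If $X\in2I$ with $|X|$ large and $a_I\ne0$, then $B_I$ meets the support of $f$, and so $\ell(I)\gtrsim|X|$. Thus $|F(X)|+|X|\,|\nabla F(X)|\le C_f|X|^{-d}$ for large $X$. Cutting off $F-f$, first at infinity and then near $E$, and using \eqref{e:layer}, we find that $F-f\in W_0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:flux}: the antisymmetric potential}
Only \eqref{e:flux} remains to be proved. On $\R^n\setminus P_I$ define
\[
\tau_I=A_I\nabla a_I,\qquad w_I=(c_I|\xi_I|)^{d+1-n},\qquad\Phi_I=w_I\,(\tau_I\otimes\xi_I-\xi_I\otimes\tau_I).
\]
Here $(a\otimes b)_{ij}=a_ib_j$, and for a matrix field we write $(\dv\Phi)_i=\sum_j\partial_j\Phi_{ij}$. By \eqref{e:defa}, the constant vector $\tau_I$ is parallel to $P_I$, so $\tau_I\cdot\nabla$ annihilates $w_I\xi_I$. By homogeneity,
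\[
\dv(w_I\xi_I)=(n-d)\,w_I+(d+1-n)\,w_I=w_I .
\]
Therefore
\begin{equation}\label{e:potential}
\dv\Phi_I=\tau_I\dv(w_I\xi_I)-(\tau_I\cdot\nabla)(w_I\xi_I)=w_I\tau_I .
\end{equation}

We glue these matrices in the same way as the affine maps, and set
\[
\Phi=\sum_{I\in\dW}\theta_I\Phi_I,\qquad H=w^{-1}(\dA\nabla F-\dv\Phi).
\]
On $I\cap2J$, the estimates \eqref{e:Dbeta}, \eqref{e:planesclose} and \eqref{e:aI} give
\[
\frac{|w_I-w_J|}{w}+\frac{|\xi_I-\xi_J|}{\ell(I)}\lesssim\alpha_I+\alpha_J,\qquad|\tau_I|\lesssim g_I,\qquad|\tau_I-\tau_J|\lesssim e_I .
\]
Since $\sum\theta_J=1$ and $\sum\nabla\theta_J=0$, it follows from \eqref{e:potential} that on $I$
\[
|\dv\Phi-w_I\tau_I|\le\sum_{J\sim I}\theta_J|w_J\tau_J-w_I\tau_I|+\sum_{J\sim I}|\nabla\theta_J|\,|\Phi_J-\Phi_I|\lesssim e_Iw .
\]
By Lemma \ref{l:aI} and \eqref{e:Dbeta}, we also have $|\dA\nabla F-w_I\tau_I|\lesssim(e_I+|A-A_I|g_I)w$ on $I$. Hence
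\begin{equation}\label{e:H}
\Big(\fint_I|H|^2\,dX\Big)^{1/2}\lesssim e_I .
\end{equation}

The matrix $\Phi$ is smooth and antisymmetric, so $\int\dv\Phi\cdot\nabla v=0$ for $v\in C_c^\infty(\om)$. In other words,
\begin{equation}\label{e:FH}
\int_\om\dA\nabla F\cdot\nabla v\,dX=\int H\cdot\nabla v\,dm .
\end{equation}
The last paragraph of the proof of Lemma \ref{l:aI} shows that $|H(X)|\le C_f(1+|X|)^{-d-1}$. So $H\in L^2(m)$, and \eqref{e:FH} extends to all $v\in W_0$. Finally, by \eqref{e:H},
\[
\int|H|\,|\nabla v|\,dm\lesssim\sum_Ie_I\,s_I(v)\,\ell(I)^d\lesssim\int\dS_De\cdot\dS v\,d\s .
\]
H\"older's inequality and Lemma \ref{l:dorronsoro} give \eqref{e:flux}.\qed

\section{Solvability of the regularity problem}\label{s:solvability}

We now assume in addition that $(D_q)$ is solvable for $L^*$, where $q=p'$.

\subsection{A square function estimate for Green potentials}
Estimates of the following type go back to \cite{KP}. See also \cite{DaFMa,MPT,Man}. For nonnegative data there is a short proof.

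\begin{lemma}\label{l:SN}
Let $h\ge0$ be bounded and compactly supported in $\om$, and let $v\in W_0$ solve $L^*v=h$. Then $\|\dS v\|_q\lesssim\|\dN v\|_q$.
\end{lemma}

\begin{proof}
Recall that $I\subset\Gamma(x)$ for $x\in Q_I$. By Lemma \ref{l:goodlambda}, it suffices to prove that for $R\in\dD$ and $\lambda>0$,
\begin{equation}\label{e:cme}
\sum_{I:\,Q_I\subset R,\ v<\lambda\text{ on }I}s_I(v)^2\ell(I)^d\lesssim\lambda^2\s(R).
\end{equation}
Choose $J\in\dW$ with $\dist(J,R)\lesssim\ell(R)$ and $\delta\ge C_*\ell(R)$ on $J$. Put $G_R=\fint_JG(Y,\cdot)\,dY$ and $\omega_R=\fint_J\omega^Y\,dY$. Note that $v\ge0$. Let $\phi=(\lambda-v)_+$ and $\psi=(\lambda^2-\phi^2)/2$. Both $\phi G_R$ and $\psi$ belong to $W_0$, and $\nabla\psi=\phi\nabla v$. Therefore
\[
0\le\int\dA\nabla(\phi G_R)\cdot\nabla v=\int\dA\nabla G_R\cdot\nabla\psi-\int_{\{v<\lambda\}}G_R\,\dA\nabla v\cdot\nabla v .
\]
The first integral on the right equals $\fint_J\psi\le\lambda^2/2$. We obtain
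\begin{equation}\label{e:greenenergy}
\int_{\{v<\lambda\}}|\nabla v|^2G_R\,dm\lesssim\lambda^2 .
\end{equation}

By \eqref{e:bourgain}, $\omega_R(R)\ge c_0$ for a constant $c_0>0$. Consider the maximal cubes $R'\subset R$ with $\omega_R(R')\le\frac{c_0}2\s(R')/\s(R)$. If $Q_I\subset R$ lies in none of them, then $G_R\gtrsim\ell(I)/\s(R)$ on $I$, by \eqref{e:cfms1}. Since $s_I(v)^2\ell(I)^d\approx\ell(I)\int_I|\nabla v|^2dm$, these $I$ contribute at most $C\lambda^2\s(R)$ to \eqref{e:cme}, by \eqref{e:greenenergy}.

The set $Z=R\setminus\bigcup R'$ has $\omega_R(Z)\ge c_0/2$. On the other hand, \eqref{e:Dq} with $\Psi=\one_Z$ gives $\omega_R(Z)^q\s(Q_J)\lesssim\s(Z)$. Hence $\sum\s(R')\le(1-c)\s(R)$ for a constant $c>0$. Repeating the argument in each $R'$ and summing a geometric series, we get \eqref{e:cme}.
\end{proof}

\subsection{Proof of Theorem \ref{t:A}}
Let $F$ be as in Proposition \ref{p:flux}, and set
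\[
z=u_f-F\in W_0,\qquad z_I=\ell(I)^{-1}\fint_{2I}|z|\,dX .
\]
On $2I$, the operator $L$ is a constant multiple of a uniformly elliptic one. The Caccioppoli and Moser inequalities for $u_f-F(X_I)$ give
\[
\Big(\fint_I|\nabla u_f|^2\Big)^{1/2}\lesssim z_I+\sup_{2I}|\nabla F| .
\]
In view of \eqref{e:gradF}, it is enough to show that $z^*:=\max_{I\in\dW_0}z_I\one_{Q_I}$ satisfies $\|z^*\|_p\lesssim\|g\|_p$ for every finite family $\dW_0\subset\dW$.

Write $z^*=\sum_{I\in\dW_0}z_I\one_{E_I}$, with disjoint sets $E_I\subset Q_I$. Take $\psi\ge0$ with $\|\psi\|_q=1$ and $\|z^*\|_p=\int z^*\psi\,d\s$. Put
\[
t_I=\int_{E_I}\psi\,d\s,\qquad h_\pm=\one_{\{\pm z>0\}}\sum_{I\in\dW_0}\frac{t_I}{\ell(I)}\frac{\one_{2I}}{|2I|},\qquad\Psi=\sum_{I\in\dW_0}\frac{t_I}{\s(Q_I)}\one_{Q_I}.
\]
For $\phi\ge0$ we have $\int\Psi\phi\,d\s\lesssim\int\psi\,\dM\phi\,d\s\lesssim\|\phi\|_p$, so $\|\Psi\|_q\lesssim1$.

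Let $v_\pm\in W_0$ solve $L^*v_\pm=h_\pm$. By \eqref{e:cfms2}, $0\le v_\pm(Y)\lesssim\int\Psi\,d\omega^Y$. Hence $\|\dN v_\pm\|_q\lesssim1$ by \eqref{e:Dq}, and $\|\dS v_\pm\|_q\lesssim1$ by Lemma \ref{l:SN}. Using the equations for $v_\pm$ and $u_f$, and then \eqref{e:flux}, we conclude that
\begin{align*}
\|z^*\|_p=\int z\,(h_+-h_-)\,dX&=\int\dA\nabla z\cdot\nabla(v_+-v_-)\,dX\\
&=-\int\dA\nabla F\cdot\nabla(v_+-v_-)\,dX\lesssim\|g\|_p .
\end{align*}
This proves (1).

The operator $L_\beta$ is symmetric and DKP. Its elliptic measure is in $A_\infty(\s)$ when $E$ is UR, by the main theorem of \cite{DM23} or of \cite{Fen22}. This implies $(D_q)$ for all sufficiently large $q$ \cite[Section 4]{MZ}. So (2) follows from (1).\qed

\section{Windows and Lipschitz functions with small gradient}\label{s:windows}

We turn to Theorem \ref{t:B}. This section uses only the Ahlfors regularity of $E$. From now on, $k$ is the largest integer \emph{strictly} smaller than $d$. Thus $0\le k\le n-2$. Recall that $\delta=\dist(\cdot,E)$ is defined on all of $\R^n$.

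\begin{definition}
A cube $Q\in\dD$ is \emph{$\ve$-ruled} if there is $W\in\dG(n,k+1)$ such that
\[
\delta(y+z)\le\ve\ell(Q)\qquad\text{for all }y\in E\cap2B_Q\text{ and all }z\in W\text{ with }|z|\le2\ell(Q).
\]
\end{definition}

\begin{lemma}\label{l:ruled}
Suppose that for each $\ve\in(0,1)$ there is $C_\ve$ such that
\begin{equation}\label{e:goal}
\sum_{Q\subset R_0,\ Q\text{ not $\ve$-ruled}}\s(Q)\le C_\ve\,\s(R_0)\qquad\text{for all }R_0\in\dD.
\end{equation}
Then $d$ is an integer and $E$ is UR.
\end{lemma}

\begin{proof}
By \eqref{e:goal}, an $\ve$-ruled cube $Q$ exists for every $\ve$. Then $E\cap4B_Q$ contains $\gtrsim\ve^{-k-1}$ points that are $\ve\ell(Q)$-separated, while Ahlfors regularity allows only $\lesssim\ve^{-d}$. Hence $d=k+1$.

If $Q$ is $\ve$-ruled, $x\in Q$ and $\ell(Q)/2<r\le\ell(Q)$, then the planes $y+W$ with $y\in E\cap B(x,r)$ show that $(x,r)$ is $2\ve$-good. So Theorem \ref{t:baup} applies.
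\end{proof}

\subsection{Windows}
Let $\eta,\kappa\in(0,1)$ be parameters. A window is a range of scales over which a line can stay close to $E$ only if it is almost parallel to a given subspace.

\begin{definition}
Let $V\in\dG(n,k)$, $z\in\R^n$ and $0<a\le b$. We say that $[a,b]$ is a \emph{$V$-window for $z$} if $\delta(z)\le\kappa a/4$ and every vector $v$ with
\begin{equation}\label{e:line}
|v|\le1\qquad\text{and}\qquad\delta(z+tv)\le\kappa|t|\quad\text{whenever }a\le|t|\le b
\end{equation}
satisfies $\dist(v,V)\le\eta$.
\end{definition}

\begin{lemma}\label{l:flatten}
There is an integer $K=K(n,\eta,\kappa)$ with the following property. Let $V\in\dG(n,k)$, $s>0$, and let $U\subset\R^n$ be open. Suppose that every $z\in U$ has $V$-windows $[a_1,b_1],\dots,[a_K,b_K]$ with $b_1\le s$ and $2b_{i+1}\le a_i$. Then for each unit vector $e\perp V$ there is a $3$-Lipschitz function $h:\R^n\to\R$ such that
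\[
e\cdot z-s\le h(z)\le e\cdot z\quad\text{for all }z,\qquad|\nabla h|\le2\eta\quad\text{a.e. in }U.
\]
\end{lemma}

\begin{proof}
The main step is to show that every $1$-Lipschitz curve $\gamma:[0,s]\to\R^n$ satisfies
\begin{equation}\label{e:curve}
|e\cdot(\gamma(s)-\gamma(0))|\le2\eta s+|\{t:\gamma(t)\notin U\}| .
\end{equation}
Extend $\gamma$ to $\R$ by constants, and set $\phi=\delta\circ\gamma$ and $\zeta=\kappa/30$. For a dyadic subinterval $J$ of $[0,s)$, let $v_J=\fint_J\gamma'$. We single out two families of such intervals.

Call $J$ \emph{bent} if no affine map approximates $(\gamma,\phi)$ within $\zeta|J|$ on $3J$. By Dorronsoro's theorem on the line \cite{Dor}, the numbers $|J|^{-1}\inf_a\sup_{3J}|(\gamma,\phi)-a|^2$, with $a$ affine, have sum $\lesssim_n s$. So the lengths of the bent intervals add up to at most $C\zeta^{-2}s$.

Call $[0,s)$ \emph{turning}. Inductively, if $T$ is turning, call turning the maximal intervals $J\subset T$ with $|v_J-v_T|>\zeta$. By the orthogonality of martingale differences, the lengths of the turning intervals add up to at most $(1+\zeta^{-2})s$.

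Let $Z$ be the set of $t$ that lie in at least $K$ intervals which are bent or turning. We fix $K$ so large that $|Z|\le\eta s$. Suppose that $t\in[0,s)\setminus Z$ and $z=\gamma(t)\in U$. The $K$ families $\{J\ni t:a_i\le|J|<2b_i\}$ are disjoint. So one of them, corresponding to a window $[a,b]$, contains no bent or turning interval. Its members all have the same smallest turning ancestor $T$, and they satisfy $|v_J-v_T|\le\zeta$.

Given $r$ with $a\le|r|\le b$, take $J$ in this family with $|r|\le|J|<2|r|$. The affine approximation of $\gamma$ on $3J$ has slope within $2\zeta$ of $v_J$. Hence
\[
|\gamma(t+r)-z-rv_T|\le2\zeta|J|+3\zeta|r|\le7\zeta|r| .
\]
As $\phi$ is nonnegative and nearly affine on $3J$,
\[
\phi(t+r)\le\phi(t+r)+\phi(t-r)\le2\phi(t)+4\zeta|J|\le\kappa a/2+8\zeta|r| .
\]
Adding these bounds gives $\delta(z+rv_T)\le\kappa|r|$. Thus $v_T$ satisfies \eqref{e:line}, and so $|e\cdot v_T|\le\eta$.

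We have shown that the maximal dyadic intervals $T$ with $|e\cdot v_T|\le\eta$ cover $\gamma^{-1}(U)\cap[0,s)\setminus Z$. Together they contribute at most $\eta s$ to $|\int_0^se\cdot\gamma'|$. This proves \eqref{e:curve}.

Now let $\varrho=2\eta+\one_{\R^n\setminus U}$. Cut any polygonal path $\gamma$ from $y$ to $z$ into arcs of length $s$ and one shorter arc. By \eqref{e:curve}, $e\cdot(z-y)\le s+\int_\gamma\varrho$, where the integral is with respect to arc length. Define
\[
h(z)=\inf\Big\{e\cdot y+\int_\gamma\varrho\ :\ y\in\R^n,\ \gamma\text{ a polygonal path from }y\text{ to }z\Big\}.
\]
Then $e\cdot z-s\le h(z)\le e\cdot z$. Moreover $|h(z)-h(z')|\le\int_{[z,z']}\varrho$, which gives both gradient bounds.
\end{proof}

\subsection{A stopping time argument}\label{ss:stopping}
Call vectors $v_1,\dots,v_{k+1}$ in the closed unit ball \emph{independent} if each lies at distance at least $\eta/4$ from the span of the preceding ones. There is $C_\eta\ge1$ such that every $z$ in the span of independent vectors can be written as $z=\sum t_iv_i$ with $\sum|t_i|\le C_\eta|z|/2$. Given $\ve,\eta\in(0,1)$, we take
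\begin{equation}\label{e:parameters}
\kappa=\min\Big(\frac\eta4,\ \frac{\ve}{n+3C_\eta}\Big),\qquad\Lambda\ge\frac8\kappa,
\end{equation}
and a finite $\eta/2$-net $\dV$ in $\dG(n,k)$.

For $R\in\dD$, let $\Stop(R)$ be the family of maximal cubes $Q\subset R$ such that $\Lambda^2\ell(Q)\le\ell(R)$ and, for some $V\in\dV$,
\begin{equation}\label{e:stop}
[\Lambda\ell(Q),\ \ell(R)/\Lambda]\text{ is a $V$-window for every }z\in2B_Q .
\end{equation}
We choose one such $V$ and call it the \emph{type} of $Q$. Let $\Tree(R)$ be the family of cubes $Q\subset R$ that are not contained in any cube of $\Stop(R)$.

\begin{lemma}\label{l:tree}
For every $R\in\dD$,
\[
\sum_{Q\in\Tree(R),\ Q\text{ not $\ve$-ruled}}\s(Q)\lesssim_{\ve,\eta,\Lambda}\s(R).
\]
\end{lemma}

\begin{proof}
Let $b=\ell(R)/\Lambda$. After discarding boundedly many generations, we need only consider cubes with $(\Lambda+C_\eta)\ell(Q)\le b$. Fix a finite $\kappa$-net $\Theta$ in the closed unit ball.

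Let $Q\in\Tree(R)$ be such a cube, and let $V\in\dV$. Then \eqref{e:stop} fails at some $z\in2B_Q$. Since $\delta(z)\le2\ell(Q)\le\kappa\Lambda\ell(Q)/4$, some vector at distance greater than $\eta$ from $V$ satisfies \eqref{e:line}. Replace $z$ by $x_Q$, and the vector by a nearby $v\in\Theta$. Then $\dist(v,V)\ge3\eta/4$ and
\begin{equation}\label{e:lineQ}
\delta(x_Q+tv)\le\Lambda\ell(Q)+3\kappa|t|\qquad\text{for }|t|\le b,
\end{equation}
the case $|t|<\Lambda\ell(Q)$ being trivial. As $\dV$ is an $\eta/2$-net, for every subspace of dimension at most $k$ there is a $v\in\Theta$ at distance at least $\eta/4$ from it which satisfies \eqref{e:lineQ}. By induction, there are independent vectors $v_1,\dots,v_{k+1}\in\Theta$ which all satisfy \eqref{e:lineQ}.

The number of possible tuples is bounded. So we fix one, and let $\dP$ be the family of cubes $Q$ as above for which it satisfies \eqref{e:lineQ}. We may assume that $\dP\neq\varnothing$. The function
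\[
\rho(y)=\inf_{Q\in\dP}\big(|y-x_Q|+\Lambda\ell(Q)\big)
\]
is $1$-Lipschitz, and $\delta(y+tv_i)\le\rho(y)+3\kappa|t|$ for all $y$, all $i$ and $|t|\le b$.

Let $Q\in\dP$, and suppose that $\rho\le\kappa\ell(Q)$ on $E\cap(C_\eta+3)B_Q$. We claim that $Q$ is $\ve$-ruled, with $W$ the span of the $v_i$. Let $y_0\in E\cap2B_Q$, and let $z=\sum t_iv_i$ with $\sum|t_i|\le C_\eta\ell(Q)$. Let $y_i$ be a point of $E$ nearest to $y_{i-1}+t_iv_i$. By induction, each $y_i$ lies in $(C_\eta+3)B_Q$ and
\[
\Big|y_i-y_0-\sum_{j\le i}t_jv_j\Big|\le\sum_{j\le i}\big(\kappa\ell(Q)+3\kappa|t_j|\big)\le\ve\ell(Q).
\]
The case $i=k+1$ proves the claim.

Therefore, if $Q\in\dP$ is not $\ve$-ruled, there is $y\in E\cap(C_\eta+3)B_Q$ with $\rho(y)>\kappa\ell(Q)$. On the set $Z_Q=E\cap B(y,\kappa\ell(Q)/2)$ we have
\[
\kappa\ell(Q)/2\le\rho\le(\Lambda+C_\eta+4)\ell(Q).
\]
Hence the sets $Z_Q$ have bounded overlap. They lie in a fixed dilate of $B_R$ and satisfy $\s(Z_Q)\gtrsim_\kappa\s(Q)$. The lemma follows.
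\end{proof}

\section{From the regularity problem to uniform rectifiability}\label{s:converse}

In this section, implicit constants depend only on $n$, $d$ and the Ahlfors regularity, corkscrew and ellipticity constants. In particular they do not depend on $C_0$, $\ve$, $\eta$, $\kappa$, $\Lambda$ or $K$.

\subsection{A lower bound for the energy}
Because $\om$ need not be connected, boundary oscillation alone does not force a function to have energy. It does so when the level sets of the boundary data have codimension at least two.

\begin{lemma}\label{l:energy}
There is $\ve_0\in(0,1)$ with the following property. Let $B$ be a ball centered on $E$ of radius $r<\diam E$, let $V\in\dG(n,k)$, and let $u:\R^n\to\R^l$ be a Lipschitz map such that
\begin{equation}\label{e:separate}
|u(y)-u(z)|\ge\tfrac12\dist(y-z,V)-\ve_0r\qquad\text{for }y,z\in E\cap B.
\end{equation}
Then $\int_B|\nabla u|^2\,dm\gtrsim r^{d+1}$.
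\end{lemma}

\begin{proof}
Take $r=1$. Let $B'\subset B\cap\om$ be a corkscrew ball, and let $\bar u=\fint_{B'}u$. Set $Z=\{y\in E\cap B:|u(y)-\bar u|\le\ve_0\}$. Place the origin at a point of $Z$, or anywhere if $Z$ is empty. By \eqref{e:separate}, $Z$ lies within $6\ve_0$ of $V$.

Since $k<d$, \eqref{e:tube} gives a point $y_0\in E\cap\frac12B$ with $\dist(y_0,V)\ge c$. Since $k+1\le n-1$, there is $Y\in\frac12B'$ with $\dist(Y,V+\R y_0)\ge c$. For $0\le t\le1$, the distance from $(1-t)y_0+tY$ to $V$ is then at least $\max(ct,c-2t)$. Consequently there is $c'>0$, independent of $\ve_0$, such that $B(Y,c')\subset B'$ and such that the open $c'$-neighbourhood $T$ of the segment $[y_0,Y]$ lies in $B$, at distance at least $c'$ from $V$. We fix $\ve_0<c'/6$. Then $T\cap Z=\varnothing$.

The function $(\ve_0-|u-\bar u|)_+$ vanishes on $E\cap T$, so its product $\phi$ with $\one_\om$ is Lipschitz on $T$. By Lemma \ref{l:poincare}, and the Poincar\'e inequality on $B'$, where $w\ge1$,
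\[
\ve_0|B(Y,c')|\le\int_T\phi\,dX+\int_{B'}|u-\bar u|\,dX\lesssim\Big(\int_B|\nabla u|^2\,dm\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Reduction to a packing estimate}
Assume one of the two hypotheses of Theorem \ref{t:B}. We must prove \eqref{e:goal}, so fix $\ve\in(0,1)$ and $R_0\in\dD$. Let $N\ge8/c_1$ be a large integer, to be chosen in terms of $C_0$ and the implicit constants. Set $\eta=1/N$, take $\kappa$ from \eqref{e:parameters}, put
\[
\Lambda=\max\Big(\frac8\kappa,\ \frac{\sqrt n}{\ve_0\eta}\Big),
\]
and take $K$ from Lemma \ref{l:flatten}.

Let $\Top$ consist of the cubes of $\Stop(R_0)$, their own stopping cubes, and so on. The families $\Tree(R)$, for $R\in\Top\cup\{R_0\}$, partition the cubes contained in $R_0$. Let $\Top_V$ be the family of cubes of $\Top$ of type $V$. By Lemma \ref{l:tree}, and since $\dV$ is finite, it suffices to show that for each $V\in\dV$
\begin{equation}\label{e:topV}
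\sum_{Q\in\Top_V}\s(Q)\le2NK\,\s(R_0).
\end{equation}

Fix $V$ and a cube $R\in\Top_V\cup\{R_0\}$. For $Q\in\Top_V$ with $Q\subsetneq R$, define the \emph{rank} of $Q$ as the number of $Q'\in\Top_V$ with $Q\subset Q'\subsetneq R$. Let $\dF$ be any finite family of cubes whose ranks belong to $\{K,2K,\dots,NK\}$. We will prove that
\begin{equation}\label{e:key}
\sum_{Q\in\dF}\s(Q)\lesssim\big(C_0\sqrt N+\theta_0N\big)\s(R).
\end{equation}

Let us see why this is enough. If $\theta_0$ is small and $N$ is large, \eqref{e:key} gives $\sum_{\dF}\s(Q)\le\frac N2\s(R)$. Cubes of equal rank are disjoint, and their union decreases as the rank grows. So the cubes of rank $NK$ cover at most half of $R$. Iterating this inside each of them, starting from $R=R_0$, gives \eqref{e:topV}.

\subsection{The test functions}

\begin{lemma}\label{l:test}
For $Q\in\dF$ let $r_Q=\eta\ell(Q)$. There are Lipschitz functions $f_Q$ and $\vp_Q$, supported in $\frac13B(Q)$, with the following properties.
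\begin{enumerate}
\item For every choice of signs $\varsigma=(\varsigma_Q)\in\{\pm1\}^\dF$, the function $f_\varsigma=\sum_Q\varsigma_Qf_Q$ is $C_1$-Lipschitz, where $C_1\lesssim1$.
\item $|\vp_Q|\le1$, $|\nabla\vp_Q|\lesssim r_Q^{-1}$, and $\vp_Q=0$ where $\delta\ge r_Q$.
\item $\dE(f_Q,\vp_Q)\gtrsim\s(Q)$, and $\int|\nabla u_{f_Q}|^2\,dm\lesssim r_Q\s(Q)$.
\end{enumerate}
Moreover, no point lies in more than $N$ of the balls $\frac13B(Q)$, $Q\in\dF$.
\end{lemma}

\begin{proof}
Fix $Q\in\dF$, and write $r=r_Q$ and $s=\ell(Q)/\Lambda$. Then $\sqrt n\,s\le\ve_0r$. Let $U_Q$ be the union of the balls $B_{Q'}$ with $Q'\in\dF$ and $Q'\subsetneq Q$.

For such a $Q'$ there are cubes $Q=Q_0\supsetneq Q_1\supsetneq\dots\supsetneq Q_K\supset Q'$ in $\Top_V$. For $i\ge1$ we have $Q_i\in\Stop(R_i)$ for some $R_i\subset Q_{i-1}$, and $B_{Q'}\subset2B_{Q_i}$. By \eqref{e:stop}, the intervals $[\Lambda\ell(Q_i),\ell(R_i)/\Lambda]$ are $V$-windows for every point of $B_{Q'}$. Thus $U_Q$ satisfies the hypothesis of Lemma \ref{l:flatten}. Apply that lemma to the vectors of an orthonormal basis of $V^\perp$, to obtain functions $h_1,\dots,h_{n-k}$.

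Let $0\le\chi\le1$ be supported in $\frac13B(Q)$ and equal to $1$ on $\frac14B(Q)$, with $|\nabla\chi|\lesssim\ell(Q)^{-1}$. Define
\[
\mathbf f=r\chi\,\big(e^{ih_1/r},\dots,e^{ih_{n-k}/r}\big):\R^n\to\mathbb C^{n-k}=\R^{2(n-k)}.
\]
Since $r|\nabla\chi|\lesssim\eta$, we have
\begin{equation}\label{e:flat}
|\mathbf f|\lesssim r,\qquad|\nabla\mathbf f|\lesssim1\ \text{ a.e.},\qquad|\nabla\mathbf f|\lesssim\eta\ \text{ a.e. in }U_Q .
\end{equation}
If $y,z\in\frac14B(Q)$ and $|y-z|\le2r$, then $|h_j(y)-h_j(z)|\le2r+s\le\pi r$, and therefore
\[
|\mathbf f(y)-\mathbf f(z)|\ge\frac12\Big(\sum_j|h_j(y)-h_j(z)|^2\Big)^{1/2}\ge\frac12\dist(y-z,V)-\ve_0r .
\]
The ball $\frac14B(Q)$ contains $\gtrsim\eta^{-d}$ disjoint balls of radius $r$ centered on $E$. In each of them, Lemma \ref{l:energy} applies to $\mathbf f+\mathbf v$ for every smooth $\mathbf v$ compactly supported in $\om$. By \eqref{e:energy}, some real component $f_Q$ of $\mathbf f$ satisfies
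\[
\dE(f_Q,f_Q)\gtrsim\eta^{-d}r^{d+1}\approx r\,\s(Q).
\]

Let $\vp_Q=r^{-1}(1-\delta/r)_+f_Q$. Then (2) is clear. Since $r\vp_Q=f_Q$ on $E$, the first part of (3) holds. For the same reason, \eqref{e:energy} and \eqref{e:layer} give $\int|\nabla u_{f_Q}|^2dm\lesssim r^2\int|\nabla\vp_Q|^2dm\lesssim r\s(Q)$.

Finally, fix $z\in\R^n$. The cubes $Q\in\dF$ with $z\in\frac13B(Q)$ are nested, so there are at most $N$ of them. If $Q'$ is the smallest, then $z\in B_{Q'}\subset U_Q$ for all the others. By \eqref{e:flat}, $|\nabla f_\varsigma|\lesssim1+N\eta=2$ almost everywhere.
\end{proof}

Below, $B=2B_R$. This ball contains the supports of all the $f_Q$ and $\vp_Q$. The signs $\varsigma_Q$ are independent and uniformly distributed, and $\mathbb E$ denotes the expectation.

\subsection{Proof of Theorem \ref{t:B}: the case of hypothesis (2)}
We test with a Riesz product of Salem--Zygmund type,
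\[
\vp_\varsigma=\sqrt N\,\operatorname{Im}\prod_{Q\in\dF}\Big(1+\frac{i\varsigma_Q\vp_Q}{\sqrt N}\Big).
\]
This function is Lipschitz and supported in $B$. At each point at most $N$ factors differ from $1$, so $|\vp_\varsigma|\le\sqrt N(1+1/N)^{N/2}\le2\sqrt N$. Also $\mathbb E[\varsigma_Q\vp_\varsigma]=\vp_Q$. By Lemma \ref{l:test} and the hypothesis,
\[
\sum_{Q\in\dF}\s(Q)\lesssim\sum_{Q\in\dF}\dE(f_Q,\vp_Q)=\mathbb E\,\dE(f_\varsigma,\vp_\varsigma)\lesssim C_0\sqrt N\,\s(R).
\]
This gives \eqref{e:key}.\qed

\subsection{Proof of Theorem \ref{t:B}: the case of hypothesis (1)}
Now the conormal derivative need not be a measure. We use instead the flux through the boundary of a sawtooth region. Write $u_Q=u_{f_Q}$, and set
\[
\dU=\Big(\sum_{Q\in\dF}|\nabla u_Q|^2\Big)^{1/2},\qquad E_0=\{x\in R:\Nt\dU(x)\le2C_0C_1\}.
\]
For vectors $v_Q$ in a real Hilbert space, the random variable $Z=\|\sum\varsigma_Qv_Q\|^2$ satisfies $\mathbb EZ=\sum\|v_Q\|^2$ and $\mathbb EZ^2\le3(\mathbb EZ)^2$. By the Paley--Zygmund inequality, $Z\ge\frac14\mathbb EZ$ with probability at least $3/16$. If $x\in R\setminus E_0$, apply this in $L^2(B(X,\delta(X)/4))$ for a suitable $X\in\Gamma(x)$. We find that $\Nt(\nabla u_{f_\varsigma})(x)>C_0C_1$ with probability at least $3/16$. By Fubini's theorem and the hypothesis,
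\begin{equation}\label{e:E0}
\s(R\setminus E_0)\lesssim\theta_0\,\s(R).
\end{equation}
In particular $E_0\neq\varnothing$ if $\theta_0$ is small.

For a small $t>0$, let $\rho=\dist(\cdot,E_0)+t$, and let
\[
\psi=\min\big(1,(9-12\,\delta/\rho)_+\big),\qquad\Sigma=\big\{X\in B\cap\om:\tfrac23\le\delta(X)/\rho(X)\le\tfrac34\big\}.
\]
The function $\psi$ is Lipschitz, equals $1$ on $E$, and vanishes where $\delta\ge\frac34\rho$. In $B\cap\om$ it satisfies $|\nabla\psi|\lesssim\delta^{-1}\one_\Sigma$. For $X\in\om$, let $\hat X$ be a nearest point of $E$, and put $\Delta_X=E\cap B(\hat X,\delta(X)/6)$. Since $\rho$ is $1$-Lipschitz,
\begin{equation}\label{e:shadow}
\delta(X)\le\tfrac34\rho(X)\quad\Longrightarrow\quad\rho\ge\delta(X)/6\ \text{ on }\Delta_X .
\end{equation}
We need two estimates:
\begin{gather}
\int_\Sigma\dU\,\frac{dm}\delta\lesssim C_0\,\s(R),\label{e:saw1}\\
m\big(\{X\in\tfrac13B(Q):\delta(X)\le r_Q,\ \psi(X)\ne0\}\big)\lesssim r_Q\,\s(Q\setminus E_0)+t\,\s(Q).\label{e:saw2}
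\end{gather}

To prove \eqref{e:saw1}, pick a point $X\in I\cap\Sigma$ in each Whitney cube $I$ that meets $\Sigma$. Then $\dist(X,E_0)<\frac32\delta(X)$, so $X\in\Gamma(x)$ for some $x\in E_0$. Hence $\int_I\dU\,\delta^{-1}dm\lesssim C_0\ell(I)^d$. By \eqref{e:shadow} and the definition of $\Sigma$, we have $\rho\approx\ell(I)$ on $\Delta_X$. The sets $\Delta_X$ therefore have bounded overlap. They lie in $3B$, so $\sum_I\ell(I)^d\lesssim\s(R)$, and \eqref{e:saw1} follows.

In \eqref{e:saw2}, the points with $\delta(X)\le6t$ contribute $\lesssim t\s(Q)$, by \eqref{e:layer}. Any other point $X$ of the set satisfies $\Delta_X\subset B(Q)$, and $\rho>t$ on $\Delta_X$ by \eqref{e:shadow}. Thus $\Delta_X\subset Q\setminus E_0$. So the Whitney cubes of a given side length $\ell\le r_Q$ that contain such a point have total $m$-measure $\lesssim\ell\,\s(Q\setminus E_0)$. Summing over dyadic $\ell$ gives \eqref{e:saw2}.

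Since $\psi=1$ on $E$, we have $\dE(f_Q,\vp_Q)=\dE(f_Q,\psi\vp_Q)$. By Lemma \ref{l:test}, the Cauchy--Schwarz inequality and \eqref{e:saw2},
\begin{align*}
\s(Q)&\lesssim\int|\nabla u_Q|\,\big(|\vp_Q|\,|\nabla\psi|+\psi\,|\nabla\vp_Q|\big)\,dm\\
&\lesssim\int_{\Sigma\cap\frac13B(Q)}|\nabla u_Q|\,\frac{dm}\delta+\s(Q)^{1/2}\Big(\s(Q\setminus E_0)+\frac t{r_Q}\s(Q)\Big)^{1/2}.
\end{align*}
As $\dF$ is finite, we may take $t$ so small that, after Young's inequality and absorption,
\[
\s(Q)\lesssim\int_{\Sigma\cap\frac13B(Q)}|\nabla u_Q|\,\frac{dm}\delta+\s(Q\setminus E_0)\qquad\text{for all }Q\in\dF.
\]
Now sum over $\dF$. Both the cubes $Q$ and the balls $\frac13B(Q)$ overlap at most $N$ times, so
\[
\sum_{Q\in\dF}\s(Q)\lesssim\sqrt N\int_\Sigma\dU\,\frac{dm}\delta+N\s(R\setminus E_0).
\]
By \eqref{e:saw1} and \eqref{e:E0}, this gives \eqref{e:key}. The proof of Theorem \ref{t:B} is complete.\qed

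\subsection{Proof of Corollary \ref{c:C}}
If $f$ is $1$-Lipschitz and supported in a ball $B$, then $\one_B$ is a Haj\l{}asz upper gradient of $f$. By Chebyshev's inequality, each of (3) and (4) implies hypothesis (1) of Theorem \ref{t:B}, with $C_0$ large. Similarly, (5) implies hypothesis (2). So each of (3), (4) and (5) implies (1).

For $d<n-1$, Theorem \ref{t:A} shows that (1) implies (2), and (2) trivially implies (3). For $d=n-1$, Gallegos \cite[Section 1.2]{Gal} proved that in a bounded corkscrew domain with UR boundary the Laplacian satisfies (4), (5), and $(R_p)$ for all $p<1$ close enough to $1$. This gives the remaining implications.\qed

\end{document}
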